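\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\title[]{Adjoint K\"ahler-Ricci flow on polarized manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{maintheorem}{Main theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Scal}{{\rm Scal}}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
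\newcommand{\vp}{\varphi}

\begin{document}
\begin{abstract}
Let $L$ be an ample line bundle on a projective manifold $M$ such that $K_M+L$ is globally generated. The Bergman measure of $K_M+L$ assigns to every K\"ahler form $\omega\in2\pi c_1(L)$ a representative ${\mathbb B}\Ric(\omega)$ of $2\pi c_1(M)$. We study the flow $\frac{\partial\omega_t}{\partial t}=-\Ric(\omega_t)+{\mathbb B}\Ric(\omega_t)$, which is the K\"ahler-Ricci flow when $L=-K_M$. It exists for all time, its Ricci potential and diameter are uniformly bounded with no stability assumption, and its entropy decreases to an algebraic invariant of $(M,L)$. If a soliton exists, the flow converges to it modulo automorphisms from every initial metric. A soliton exists if and only if $(M,L)$ satisfies a uniform algebraic stability condition, and every extremal metric in a Hodge class is a limit of rescaled solitons.
\end{abstract}
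\maketitle
\tableofcontents

%=========Section 1===================================================
\section{Introduction}
\label{sect:1}
On a Fano manifold $M$, the K\"ahler-Ricci flow
\begin{equation}
\frac{\partial\omega_t}{\partial t}=-\Ric(\omega_t)+\omega_t,\qquad \omega_0\in2\pi c_1(M), \label{eq:1.1}
\end{equation}
is well understood whether or not $M$ is K\"ahler-Einstein. It exists for all time \cite{Cao85}, and Perelman bounded its Ricci potential, scalar curvature and diameter uniformly in $t$ (cf. \cite{ST08}). Tian-Zhu \cite{TZ07} showed that it converges to a K\"ahler-Ricci soliton when there is one, under an invariance assumption on $\omega_0$. Building on \cite{TZZZ13}, Dervan-Sz\'ekelyhidi \cite{DS20} removed that assumption and computed the limit of the entropy $H$ of \cite{He16} by test configurations. Han-Li \cite{HL23} characterized the existence of a soliton by uniform stability.

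One would like to have the same theory for other polarizations. Then the last term of \eqref{eq:1.1} must be replaced by a representative of $2\pi c_1(M)$ determined by $\omega_t$. Guan \cite{Guan07} took the harmonic one:
\begin{equation}
\frac{\partial\omega_t}{\partial t}=-\Ric(\omega_t)+{\mathbb H}\Ric(\omega_t). \label{eq:1.2}
\end{equation}
This is also the pseudo-Calabi flow of \cite{CZ13}. Takahashi \cite{Tak15}, whose paper is our starting point, asked for an extension of the Tian-Zhu theorem to general polarizations through \eqref{eq:1.2}. He pointed out that its solitons, the GQE metrics, had not been related to stability, and he studied symmetric solutions on admissible projective bundles.

Very recently Chen, Cheng and Xu, and independently Tian-Zheng, proved that \eqref{eq:1.2} exists for all time and converges when the class contains a constant scalar curvature metric (see \cite{TZh} and the account given there). These theorems do not treat convergence to solitons, or estimates uniform in time in unstable classes. The other classical candidate, the Calabi flow, can become singular in finite time \cite{OAI26}. Inoue \cite{Ino21} developed a static theory of Perelman's entropy for general polarizations. As far as we know, the package of theorems available for \eqref{eq:1.1} has not been established for any smooth flow on a general polarized manifold.

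In this paper we obtain such a package by choosing a different representative. Let $M$ be a connected projective manifold of dimension $m$, and $L$ an ample line bundle such that $K_M+L$ is globally generated. Any ample line bundle has this property after multiplication by an integer $k>m(m+1)/2$ \cite{AS95}. Put $E=H^0(M,K_M+L)$ and $N=\dim E$. A metric $e^{-\vp}$ on $L$ with positive curvature $\omega=\ddb\vp$ defines a Hermitian form $h_\vp(\sigma)=\int_M|\sigma|^2e^{-\vp}$ on $E$, and two smooth positive probability measures
\[
\mu=\frac{\omega^m}{\int_M\omega^m},\qquad
\beta=\frac1N\sum_{i=1}^N|\sigma_i|^2e^{-\vp},
\]
where $(\sigma_i)$ is an $h_\vp$-orthonormal basis. Both depend only on $\omega$. Let ${\mathbb B}\Ric(\omega)=-\ddb\log\beta$ be the Ricci form of $\beta$. We call
\begin{equation}
\frac{\partial\omega_t}{\partial t}=-\Ric(\omega_t)+{\mathbb B}\Ric(\omega_t) \label{eq:1.3}
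\end{equation}
the \textbf{adjoint K\"ahler-Ricci flow}. If $L=-K_M$, then $N=1$ and ${\mathbb B}\Ric(\omega)=\omega$, so \eqref{eq:1.3} is exactly \eqref{eq:1.1}. We put
\[
u=\log\frac{\mu}{\beta},\qquad H(\omega)=-\int_Mu\,\beta\geq0 .
\]
Thus $-u$ is the Ricci potential, and $H$ is the entropy of $\beta$ relative to $\mu$. We call $\omega$ a \textbf{soliton} if the $(1,0)$-gradient $X$ of $-u$ is holomorphic. Then $\Ric(\omega)-{\mathbb B}\Ric(\omega)=L_X\omega$.

\begin{maintheorem}[Theorems \ref{the:2.2}, \ref{the:3.1}, \ref{the:4.1}, \ref{the:5.1}, \ref{the:5.2} and \ref{the:6.1}]
Let $(M,L)$ be as above. For every K\"ahler form $\omega_0\in2\pi c_1(L)$, the flow \eqref{eq:1.3} has a unique smooth solution for all $t\geq0$, and the following statements hold.
\begin{enumerate}[(1)]
\item There are $t_0$ and $C$, depending only on $m$, $N$ and an upper bound for $H(\omega_0)$, such that for $t\geq t_0$
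\[
|u_t|\leq C,\qquad \Delta u_t\leq C,\qquad {\rm diam}(M,\omega_t)\leq C .
\]
The family $(M,\omega_t)$ is Gromov-Hausdorff precompact.
\item $H(\omega_t)$ decreases to the infimum of $H$ over the class. This infimum equals $\sup_{\cT}{\bf H}(\cT)$, where $\cT$ runs over test configurations and ${\bf H}$ is the algebraic invariant of Definition \ref{def:5.1}.
\item If the class contains a soliton $\omega_*$, then $\gamma_t^*\omega_t\to\omega_*$ in $C^\infty$ for some automorphisms $\gamma_t$ of $(M,L)$. The soliton is unique up to automorphisms.
\item The class contains a soliton if and only if $(M,L)$ is uniformly stable in the sense of Definition \ref{def:5.1}.
\item If $2\pi c_1(L)$ contains an extremal metric $\omega_{\rm ext}$, then for all large $k$ the class $2\pi c_1(kL)$ contains a soliton $\omega_k$, and these can be chosen so that $k^{-1}\omega_k\to\omega_{\rm ext}$ in $C^\infty$.
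\end{enumerate}
\end{maintheorem}

No symmetry of $\omega_0$ is assumed in (3). On the other hand, the theorem concerns \eqref{eq:1.3} and Hodge classes, and it makes no claim about GQE metrics. We do not prove a bound for $|\nabla u|$ or a lower bound for $\Delta u$, and we do not describe the Gromov-Hausdorff limits in the unstable case.

The stationary equation $\mu=\beta$ and its variational functional are due to Berndtsson \cite{Bn09b} and Berman \cite{Ber10}, who proved convexity and uniqueness results for them. The slopes of this functional were studied by Darvas-Xia \cite{DX22}. We are not aware of earlier work on the flow.

The main difficulty is (1), on which (2)--(4) rest. We have ${\mathbb B}\Ric(\omega)=\omega-\alpha$, where $\alpha\geq0$ is the pull-back of a Fubini-Study form. Hence \eqref{eq:1.3} is a twisted K\"ahler-Ricci flow whose twisting form moves and has the wrong sign for Perelman's $W$-functional. We use the positivity of direct images instead. It gives an exponential integrability estimate which is intrinsic to the evolving metric and involves no background metric.

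The paper is organized as follows. Section \ref{sect:2} contains long time existence and the monotonicity of $H$. In Section \ref{sect:3} we prove the uniform estimates, and in Section \ref{sect:4} the convergence theorem. Section \ref{sect:5} relates the flow and its solitons to test configurations. In Section \ref{sect:6} we construct solitons from extremal metrics and return to admissible bundles.

%=========Section 2===================================================
\section{Adjoint K\"ahler-Ricci flow}
\label{sect:2}
Let $\cH$ be the space of smooth metrics $\vp$ on $L$ with $\omega_\vp=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j>0$. We write $\Delta f=g^{i\bar j}f_{i\bar j}$, $|\partial f|^2=g^{i\bar j}f_i\overline{f_j}$ and $\nabla f=g^{i\bar j}f_{\bar j}\partial_i$. On the level of potentials, \eqref{eq:1.3} is
\begin{equation}
\dot\vp_t=u_t=\log(\mu_{\vp_t}/\beta_{\vp_t}). \label{eq:2.1}
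\end{equation}

Let $G$ be the identity component of the group of automorphisms of $L$ covering automorphisms of $M$. It is a linear algebraic group, and it contains the scalars, which act on $\cH$ by adding constants. The flow commutes with $G$. For each $\vp$, the Lie algebra of $G$ is identified with
\[
{\mathfrak h}_\vp=\{f\in C^\infty(M,\C)\;|\;\bar\partial\nabla f=0\},
\]
and the tangent space of the orbit of $\vp$ is ${\rm Re}\,{\mathfrak h}_\vp$. The real elements of ${\mathfrak h}_\vp$ are the Killing potentials
\[
\theta_\eta(\vp)=\frac{d}{ds}\Big|_{s=0}\exp(s\sqrt{-1}\eta)^*\vp ,
\]
where $\eta$ lies in the Lie algebra of the stabilizer of $\vp$. So $\vp$ is a soliton exactly when $u=\theta_\xi(\vp)$ for such an element $\xi$. Its flow is then $\exp(t\sqrt{-1}\xi)^*\vp$, $t\in{\mathbb R}$.

For a function $f$, let $\Pi_f\in{\rm End}(E)$ be multiplication by $f$ followed by orthogonal projection to $E$. Using a fixed basis of $E$ for the determinant, put
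\[
\cB f=\frac{\sum_i(\Pi_f\sigma_i)\bar\sigma_i}{\sum_i|\sigma_i|^2},\qquad
\cL(\vp)=-\frac1N\log\det h_\vp .
\]
Then $\tr\Pi_f=N\int f\beta=N\int(\cB f)\beta$ and $\tr(\Pi_f\Pi_g)=N\int g(\cB f)\beta$. For $\sigma\in E$ and real $f$ we have
\begin{equation}
|\sigma|^2e^{-\vp}\leq Nh_\vp(\sigma)\beta,\qquad
|\cB f|\leq\|\Pi_f\|\leq\min\Big\{\sup|f|,\;N\int|f|\beta\Big\}. \label{eq:2.2}
\end{equation}
Under a variation $\delta\vp=f$ we have $\delta h=-h(\Pi_f\,\cdot,\cdot)$, and hence
\begin{equation}
\delta\cL=\int f\beta,\qquad \delta\log\beta=\cB f-f,\qquad \delta u=\Delta f+f-\cB f. \label{eq:2.3}
\end{equation}

A path $\Phi_s$ of metrics on $L$ is a \textbf{subgeodesic} if it is a locally bounded plurisubharmonic (psh) metric in the variables $(x,\zeta)$, where $s=-\log|\zeta|^2$. It is a \textbf{geodesic} if moreover $(\ddb\Phi)^{m+1}=0$. The following theorem extends from smooth to locally bounded subgeodesics by approximation.

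\begin{theorem}[\cite{Bn09a}, \cite{Bn09b}]
\label{the:2.1}
Along a subgeodesic, $\cL(\Phi_s)$ is convex, and so is $\log h_{\Phi_s}^*(e)$ for every nonzero $e\in E^*$. Here $h^*$ is the dual Hermitian form.
\end{theorem}

We also need its infinitesimal form, which is H\"ormander's estimate.

\begin{lemma}[cf. \cite{Bn09b}]
\label{lem:2.1}
For $f\in C^\infty(M,\C)$,
\[
Q(f):=\int\big(|\bar\partial f|^2-|f|^2+\bar f\,\cB f\big)\beta\geq0,
\]
with equality if and only if $f\in{\mathfrak h}_\vp$.
\end{lemma}
\begin{proof}
Put $a_i=\bar\partial(f\sigma_i)$. On $L$-valued $(m,1)$-forms the Bochner-Kodaira-Nakano identity reads $\Box''=\Box'+1$. Since $f\sigma_i-\Pi_f\sigma_i$ is the minimal solution of $\bar\partial v=a_i$, its squared norm is $\langle(\Box'+1)^{-1}a_i,a_i\rangle$. Therefore
\begin{equation}
Q(f)=\frac1N\sum_i\big\langle\Box'(\Box'+1)^{-1}a_i,a_i\big\rangle . \label{eq:2.4}
\end{equation}
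Up to a constant of modulus one, $*a_i$ is the contraction of $\sigma_i$ with $\nabla f$. As $\langle\Box'a_i,a_i\rangle=\|\bar\partial{*a_i}\|^2$, we get
\begin{equation}
\frac1N\sum_i\langle\Box'a_i,a_i\rangle=\int|\bar\partial\nabla f|^2\beta . \label{eq:2.5}
\end{equation}
Both assertions follow.
\end{proof}

\begin{lemma}
\label{lem:2.2}
Fix $\psi\in\cH$. Let $\vp_t$, $0\leq t<b\leq2$, solve \eqref{eq:2.1} with $|\vp_t-\psi|+|u_t|\leq C$. Then for $t\geq r>0$, all derivatives of $\vp_t-\psi$ are bounded and $\omega_t\geq c\,\omega_\psi$, with constants depending only on $\psi$, $C$ and $r$.
\end{lemma}
\begin{proof}
The forms $h_{\vp_t}$ lie in a compact set of positive definite forms and are uniformly Lipschitz in $t$. Thus \eqref{eq:2.1} reads $\dot\vp=\log(\omega_\vp^m/\Omega_t)+\vp-\psi$, where the volume form $\Omega_t$ is a smooth function of $h_{\vp_t}$. In particular $\omega_t^m/\omega_\psi^m$ is bounded above and below.

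Since ${\mathbb B}\Ric(\omega)\leq\omega$, the Aubin-Yau inequality gives
\[
(\partial_t-\Delta)\log\tr_{\omega_\psi}\omega_t\leq1+B\tr_{\omega_t}\omega_\psi,\qquad B=B(\psi)\geq0 .
\]
Hence $W=t\log\tr_{\omega_\psi}\omega_t-(2B+1)(\vp_t-\psi)$ satisfies
\[
(\partial_t-\Delta)W\leq(m-1)\log\tr_{\omega_t}\omega_\psi-\tr_{\omega_t}\omega_\psi+C' .
\]
The maximum principle bounds $W$ from above, so the metrics are uniformly equivalent for $t\geq r/2$. The higher estimates are the standard interior estimates for parabolic Monge-Amp\`ere equations (cf. \cite{Cao85}, \cite{SzT11}). The bootstrap applies because $\Omega_t$ is smooth in space and as regular in $t$ as $\vp_t$ is.
\end{proof}

\begin{theorem}
\label{the:2.2}
For every $\vp_0\in\cH$, the equation \eqref{eq:2.1} has a unique smooth solution on $[0,\infty)$, depending continuously on $\vp_0$. It satisfies
\begin{equation}
\sup|u_t|\leq e^{2t}\sup|u_0|,\qquad \frac{d\cL}{dt}=-H,\qquad \frac{dH}{dt}=-Q(u)\leq0 . \label{eq:2.6}
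\end{equation}
In particular, $dH/dt$ vanishes exactly at solitons.
\end{theorem}
\begin{proof}
By \eqref{eq:2.3}, the linearized equation is the heat equation plus a bounded operator of order zero. The inverse function theorem in parabolic H\"older spaces gives short time existence, uniqueness and continuous dependence. Next,
\begin{equation}
\dot u=\Delta u+u-\cB u . \label{eq:2.7}
\end{equation}
The maximum principle and \eqref{eq:2.2} give the first estimate, and then Lemma \ref{lem:2.2} extends the solution past any finite time. The formula for $\cL$ is \eqref{eq:2.3}. Since $\beta=e^{-u}\mu$, we have $\int\dot u\,\beta=\int(\Delta u)\beta=\int|\partial u|^2\beta$. Hence
\[
\frac{dH}{dt}=-\int\dot u\,\beta-\int u(\cB u-u)\beta=-Q(u). \qedhere
\]
\end{proof}

%=========Section 3===================================================
\section{Uniform estimates}
\label{sect:3}
Let $\vp_t$ be a solution with $H(\vp_0)\leq H_0$. In this section, constants depend only on $m$, $N$ and $H_0$ unless we indicate otherwise. We have
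\[
\int|u|\beta=H+2\int u_+e^{-u}\mu\leq H_0+1 .
\]
So \eqref{eq:2.2} gives
\begin{equation}
|\cB u|\leq\|\Pi_u\|\leq c_0:=N(H_0+1). \label{eq:3.1}
\end{equation}

\begin{lemma}
\label{lem:3.1}
There is $C_1>0$ such that for $t\geq1$,
\[
\Delta u\leq C_1,\qquad \dot u\leq u+C_1,\qquad u\geq-C_1 .
\]
\end{lemma}
\begin{proof}
Put $Z=\dot u-u=\Delta u-\cB u$ and $y(t)=\max Z+c_0$. Then $y\geq\max\Delta u\geq0$. Differentiating \eqref{eq:2.7}, we obtain
\begin{equation}
(\partial_t-\Delta)Z=-|\partial\bar\partial u|^2+\Delta u-\partial_t(\cB u). \label{eq:3.2}
\end{equation}
To estimate the last term, consider the Hermitian operator
\[
\Theta=\Pi_{\dot u}-\Pi_{u^2}+\Pi_u^2 .
\]
Since $\Pi_u^2\leq\Pi_{u^2}$, we have $\Theta\leq\Pi_Z+\Pi_u\leq y$. On the other hand, $\tr\Theta=NQ(u)\geq0$. Hence $\Theta\geq-(N-1)y$.

Fix a point $x$ and a basis of $E$ which is orthonormal at the time in question. In matrix notation, $\cB u(x)=\partial_t\log\langle h_t^{-1}v,v\rangle$, where the fixed unit vector $v$ represents evaluation at $x$. Since $\dot h=-\Pi_u$ and $\ddot h=\Pi_{u^2}-\Pi_{\dot u}$,
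\[
\partial_t(\cB u)(x)=\langle(\Theta+\Pi_u^2)v,v\rangle-\langle\Pi_uv,v\rangle^2\geq-(N-1)y .
\]
At a maximum point of $Z$ we have $y-2c_0\leq\Delta u\leq y$. So \eqref{eq:3.2} yields
\[
y'\leq-\frac1m(y-2c_0)_+^2+Ny
\]
for almost every $t$. Therefore $y\leq C_1$ for $t\geq1$, whatever $y(0)$ is. This proves the first two inequalities.

The third follows by Perelman's argument (cf. \cite{ST08}). Suppose that $u_t+C_1\leq-\varepsilon<0$ on a nonempty open set $W$, for some $t\geq1$. By the second inequality, $u_{t+r}\leq-\varepsilon e^r$ on $W$, so $\vp_{t+r}-\vp_t\leq-\varepsilon(e^r-1)$ there. For $\omega_t$-psh functions, $\sup_M-\sup_W$ is bounded by a constant $C(W,\omega_t)$. Hence
\[
-H_0r\leq\cL(\vp_{t+r})-\cL(\vp_t)\leq\sup_M(\vp_{t+r}-\vp_t)\leq C(W,\omega_t)-\varepsilon(e^r-1),
\]
which is impossible for large $r$.
\end{proof}

For $s\geq1$ and $\tau>0$, put $w=\vp_{s+\tau}-\vp_s$. Since $e^{-t}(u+C_1)$ is nonincreasing for $t\geq1$, integration gives
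\begin{equation}
0\leq(1-e^{-\tau})(u_{s+\tau}+C_1)\leq w+C_1\tau . \label{eq:3.3}
\end{equation}
By \eqref{eq:2.3} and \eqref{eq:3.1},
\begin{equation}
|\log(\beta_s/\beta_{s+\tau})-w|\leq c_0\tau . \label{eq:3.4}
\end{equation}
The function $z(t)=\int\log(\beta_s/\beta_t)\beta_s$ vanishes at $t=s$. By Jensen's inequality it satisfies
\[
z'\leq\int u_t\beta_s+c_0=z+\int\log(\mu_t/\beta_s)\beta_s+c_0\leq z+c_0 .
\]
Thus $z(s+\tau)\leq c_0e^\tau$. Together with \eqref{eq:3.3} and \eqref{eq:3.4}, this gives
\begin{equation}
\int|w|\beta_s\leq C(\tau). \label{eq:3.5}
\end{equation}

We will upgrade \eqref{eq:3.5} to an exponential bound whose exponent does not depend on $\tau$. The next two lemmas concern a single metric $\vp\in\cH$. The subgeodesic in the first is the one used by Berndtsson for the openness conjecture \cite{Bn13}. The use of an envelope in the second follows an idea of Guedj-Lu \cite{GL21}.

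\begin{lemma}
\label{lem:3.2}
Let $v\leq0$ be a bounded $\omega_\vp$-psh function with $\beta\{v<0\}\leq\frac1{4N}$. Then $\beta\{v\leq-r\}\leq2^{1-r/2}$ for all $r\geq0$.
\end{lemma}
\begin{proof}
Let $h_r$ be the Hermitian forms along the subgeodesic $\vp+\max(v+r,0)$. Then $h_0=h_\vp$. By \eqref{eq:2.2},
\[
h_2\leq\Big(\frac14+e^{-2}\Big)h_0\leq\frac12h_0 .
\]
The dual forms are log-convex by Theorem \ref{the:2.1}, so $h_r\leq2^{-r/2}h_0$ for $r\geq2$. Now sum the inequalities $\int_{\{v\leq-r\}}|\sigma_i|^2e^{-\vp}\leq h_r(\sigma_i)$ over an $h_0$-orthonormal basis. For $r\leq2$ there is nothing to prove.
\end{proof}

\begin{lemma}
\label{lem:3.3}
Assume $\beta\leq A\mu$. There is $c=c(m,N,A)>0$ with the following property. If $f$ is smooth, $g\geq0$, $K>0$ and
\[
\Delta f\geq-g,\qquad \beta\{f>0\}\leq\frac1{8N},\qquad \int_{\{f>0\}}g^m\mu\leq K^m,
\]
then $\beta\{f>r\}\leq2e^{-cr/K}$ for all $r\geq0$.
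\end{lemma}
\begin{proof}
Define $\varepsilon>0$ by $(1+\varepsilon)^m=1+\frac1{8NA}$. Let $\chi$ be a smooth convex function which vanishes on $(-\infty,0]$ and has $0\leq\chi'\leq1$. Put
\[
F=\frac{m\varepsilon}{K}\chi(f),\qquad g_1=\frac{\varepsilon}{K}\,g\,{\bf 1}_{\{f>0\}} .
\]
Then $\Delta F\geq-mg_1$ and $\|g_1\|_{L^m(\mu)}\leq\varepsilon$.

Let $v$ be the largest $\omega$-psh function below $-F$, and let $S=\{v=-F\}$. By \cite{Ber09}, $v$ is of class $C^{1,1}$, the form $\omega-\ddb F$ is nonnegative on $S$, and
\[
(\omega+\ddb v)^m={\bf 1}_S(\omega-\ddb F)^m .
\]
The arithmetic-geometric mean inequality and Minkowski's inequality give
\[
1\leq\int_S(1+g_1)^m\mu\leq(1+\varepsilon)^m-\mu(M\setminus S).
\]
So $\beta(M\setminus S)\leq\frac1{8N}$. Since $v=0$ on $S\cap\{f\leq0\}$, Lemma \ref{lem:3.2} applies to $v$ and gives $\beta\{F\geq r\}\leq2^{1-r/2}$. Letting $\chi(x)$ tend uniformly to $\max(x,0)$, we get the assertion with $c=\frac12m\varepsilon\log2$.
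\end{proof}

By Lemma \ref{lem:3.1}, we may use Lemma \ref{lem:3.3} with $A=e^{C_1}$ at every time $t\geq1$.

\begin{lemma}
\label{lem:3.4}
There are $p>1$, $t_1\geq1$ and $C$ such that $\int e^{pu_t}\beta_t\leq C$ for $t\geq t_1$.
\end{lemma}
\begin{proof}
Let $w=\vp_{s+\tau}-\vp_s$ with $s\geq1$. Then $\Delta_{\omega_s}w\geq-m$. By \eqref{eq:3.5}, there is $b=b(\tau)$ with $\beta_s\{w>b\}\leq\frac1{8N}$. Lemma \ref{lem:3.3}, applied to $w-b$ at time $s$, gives
\[
\int e^{\delta w}\beta_s\leq C(\tau),\qquad \delta=\frac{c}{2m}.
\]
Here $\delta$ is independent of $\tau$. By \eqref{eq:3.4}, $\int e^{(1+\delta)w}\beta_{s+\tau}\leq C(\tau)$. Now fix $\tau$ so large that $p:=(1+\delta)(1-e^{-\tau})>1$. The assertion follows from \eqref{eq:3.3}, with $t_1=\tau+1$.
\end{proof}

\begin{lemma}
\label{lem:3.5}
Let $q>m$ and $t\geq t_1$. If $f$ is smooth and $\Delta_{\omega_t}f\geq-g$ with $g\geq0$, then
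\[
\sup f\leq C(q)\Big(\int f_+\beta_t+\|g\|_{L^q(\mu_t)}\Big).
\]
The same holds with $\int f_+\mu_t$ in place of $\int f_+\beta_t$.
\end{lemma}
\begin{proof}
We may assume that the sum in parentheses is at most $1$. Then $\beta\{f>k\}\leq\frac1{8N}$ for $k\geq8N$. Put $a(k)=\mu\{f>k\}$ and $\kappa=\frac1m-\frac1q$. If $a(k)>0$, H\"older's inequality allows us to apply Lemma \ref{lem:3.3} to $f-k$ with $K=a(k)^\kappa$. By Lemma \ref{lem:3.4}, $\mu(S)\leq C\beta(S)^{1-1/p}$ for every Borel set $S$. Hence
\[
a(k+r)\leq C\exp\big(-c'r\,a(k)^{-\kappa}\big)\leq C(q)\,r^{-2/\kappa}a(k)^2\qquad(k\geq8N,\ r>0).
\]
Since $a\leq1$, De Giorgi's iteration lemma gives $a(k)=0$ for $k\geq C(q)$. The last assertion follows from $\beta\leq e^{C_1}\mu$.
\end{proof}

\begin{theorem}
\label{the:3.1}
There are $t_0$ and $C$, depending only on $m$, $N$ and $H_0$, such that for $t\geq t_0$ we have $|u_t|\leq C$, $\Delta u_t\leq C$ and ${\rm diam}(M,\omega_t)\leq C$. Moreover, for $q>m$, smooth $v$, $x\in M$ and $0<r\leq1$,
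\begin{equation}
\|v\|^2_{L^{2q/(q-1)}(\mu_t)}\leq C(q)\int(|\partial v|^2+v^2)\mu_t,\qquad
\mu_t\big(B_{\omega_t}(x,r)\big)\geq\frac{r^{2q}}{C(q)} . \label{eq:3.6}
\end{equation}
In particular, the family $(M,\omega_t)$ is Gromov-Hausdorff precompact.
\end{theorem}
\begin{proof}
For $s\geq t_1$, Lemma \ref{lem:3.5} and \eqref{eq:3.5} give $\vp_{s+1}-\vp_s\leq C$. So $u_{s+1}\leq C$ by \eqref{eq:3.3}. With Lemma \ref{lem:3.1}, this proves the bounds for $u$ and $\Delta u$, with $t_0=t_1+1$.

For smooth $g>0$, solve $f-\Delta f=g$. Then $f>0$ and $\int f\mu=\int g\mu$, so Lemma \ref{lem:3.5} gives $f\leq C(q)\|g\|_{L^q}$. Multiplying the equation by $v^2/f$ and integrating by parts, we get
\[
\int\frac gf\,v^2\mu\leq\int(|\partial v|^2+v^2)\mu .
\]
The Sobolev inequality follows by duality. It implies the volume bound by the usual iteration over concentric balls \cite[Chapter 2]{Heb99}. Since $\mu_t(M)=1$, there are at most $C(q)r^{-2q}$ disjoint balls of radius $r$. This gives the diameter bound and precompactness.
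\end{proof}

\begin{remark}
Guo-Phong-Song-Sturm \cite{GPSS} derive estimates like \eqref{eq:3.6} from bounds for the volume form relative to a fixed metric. No such bounds are assumed here, and the potentials $\vp_t$ may diverge modulo $G$.
\end{remark}

%=========Section 4===================================================
\section{Convergence to solitons}
\label{sect:4}
Any $\psi,\vp\in\cH$ are joined by a unique geodesic $\Phi_s$, $0\leq s\leq R$, which is of class $C^1$ and has bounded Laplacian \cite{Che00}. It is convex in $s$, and $|\Phi_s-\psi|\leq\frac sR\sup|\vp-\psi|$. We call $U=\dot\Phi_0$ its \textbf{velocity}.

Lempert's principle of least action \cite{Lem22}, applied to the convex Lagrangian $\int e^{-\dot\vp}\mu_\vp$ (which is constant along geodesics), states that
\begin{equation}
R\int e^{-U}\mu_\psi\leq\int_0^R\!\!\int e^{-\dot\vp_t}\mu_{\vp_t}\,dt \label{eq:4.1}
\end{equation}
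for every piecewise smooth path $\vp_t$, $0\leq t\leq R$, from $\psi$ to $\vp$ in $\cH$. Along the flow, the inner integral on the right equals $1$. We will also use the following form of Jensen's inequality:
\begin{equation}
H(\psi)\geq-\int U\beta_\psi-\log\int e^{-U}\mu_\psi . \label{eq:4.2}
\end{equation}
For the Fano case of the next lemma, see \cite{DS20} and \cite{His19}.

\begin{lemma}
\label{lem:4.1}
Along every solution, $H(\vp_t)\to\inf_{\cH}H$.
\end{lemma}
\begin{proof}
Let $H_\infty$ be the limit and let $\psi\in\cH$. Join $\psi$ to $\vp_0$ by a fixed path of duration $1$, and then follow the flow up to time $t$. Let $U$ be the velocity of the geodesic from $\psi$ to $\vp_t$ with $R=t+1$. By \eqref{eq:4.1}, $(t+1)\int e^{-U}\mu_\psi\leq t+C$. By Theorem \ref{the:2.1} and \eqref{eq:2.6},
\[
(t+1)\int U\beta_\psi\leq\cL(\vp_t)-\cL(\psi)\leq C-tH_\infty .
\]
Substituting these in \eqref{eq:4.2} and letting $t\to\infty$, we get $H(\psi)\geq H_\infty$.
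\end{proof}

The next proof adapts Calabi's argument for extremal metrics \cite{Cal85}.

\begin{lemma}
\label{lem:4.2}
Let $\vp_*$ be a soliton.
\begin{enumerate}[(1)]
\item If solitons $\vp^j$ converge to $\vp_*$ in $C^\infty$, then $\vp^j\in G\vp_*$ for large $j$.
\item $\vp_*$ is invariant under a maximal compact torus $\T\subset G$, and $u=\theta_\xi$ for some $\xi\in{\mathfrak t}={\rm Lie}\,\T$. The centralizer of ${\mathfrak t}$ in ${\rm Lie}\,G$ is ${\mathfrak t}_\C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $Y=\nabla u$. The Hermitian form $Q$ corresponds to the elliptic operator
\[
\cA f=-\Delta f+\bar Yf-f+\cB f ,
\]
which is self-adjoint on $L^2(\beta)$. By Lemma \ref{lem:2.1}, $\ker\cA={\mathfrak h}:={\mathfrak h}_{\vp_*}$. The difference $\cA-\bar\cA=\bar Y-Y$ is a multiple of the Killing field ${\rm Im}\,Y$, which preserves all the data. Hence $\cA$ and $\bar\cA$ commute.

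(1) Solitons are the zeros of the smooth map ${\mathcal S}(\vp)=\bar\partial\nabla_\vp u_\vp$ from $C^{4,\alpha}$ to $C^{\alpha}$. Since $Y$ is holomorphic, the variation of $\nabla u$ in the direction $f$ is $\nabla(\delta u-Yf)=-\nabla\bar\cA f$. So the derivative of ${\mathcal S}$ at $\vp_*$ is ${\mathcal S}'f=-\bar\partial\nabla\bar\cA f$, and it has injective symbol. Its kernel consists of the real functions in $\ker(\cA\bar\cA)=\ker\cA+\ker\bar\cA$. This is ${\rm Re}\,{\mathfrak h}$, the tangent space of the orbit.

By the finite dimensional implicit function theorem, there are $\gamma_j\to1$ in $G$ such that $f_j=\gamma_j^*\vp^j-\vp_*$ is orthogonal to ${\rm Re}\,{\mathfrak h}$. As ${\mathcal S}(\vp_*+f_j)=0$, the Schauder estimate gives
\[
\|f_j\|_{C^{4,\alpha}}\leq C\|{\mathcal S}'f_j\|_{C^\alpha}\leq C'\|f_j\|^2_{C^{4,\alpha}} .
\]
Hence $f_j=0$ for large $j$.

(2) Write $u=\theta_\xi$, and take a maximal torus $\T$ of the stabilizer of $\vp_*$ with $\xi\in{\mathfrak t}$. If $f\in{\mathfrak h}$ is $\T$-invariant, then $\bar\cA f=\cA f=0$. So ${\rm Re}f$ and ${\rm Im}f$ are $\T$-invariant Killing potentials, and they come from ${\mathfrak t}$ by maximality. Thus the centralizer of ${\mathfrak t}$ is ${\mathfrak t}_\C$, and $\T$ is a maximal compact torus of $G$.
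\end{proof}

We now deform the initial metric, as Tian-Zhang-Zhang-Zhu \cite{TZZZ13} did in the Fano case.

\begin{theorem}
\label{the:4.1}
Let $\vp_*$ be a soliton. For every solution $\vp_t$ of \eqref{eq:2.1}, there are $\gamma_t\in G$ such that $\gamma_t^*\vp_t\to\vp_*$ in $C^\infty$. Every soliton belongs to $G\vp_*$.
\end{theorem}
\begin{proof}
The function $d(\vp)=\inf_{\gamma\in G}\sup|\vp-\gamma^*\vp_*|$ is $G$-invariant and continuous for uniform convergence. For $a\in[0,1]$, let $\vp^a_t$ be the solution starting at $(1-a)\vp_*+a\vp_0$. By Theorem \ref{the:3.1} and \eqref{eq:2.6}, there is one constant $C$ with $|u^a_t|\leq C$ for all $a$ and $t$. By Lemma \ref{lem:4.1} and Dini's theorem, $H(\vp_t^a)\to\inf H$ uniformly in $a$. We make two observations.

(i) \emph{There is $\delta>0$ such that every soliton with $|u|\leq C$ and $d\leq\delta$ lies in $G\vp_*$.} Otherwise there are solitons outside the orbit, with $|u|\leq C$, which converge uniformly to $\vp_*$. Lemma \ref{lem:2.2}, applied to their flows for $-1\leq t<1$, shows that the convergence is smooth. This contradicts Lemma \ref{lem:4.2}.

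(ii) \emph{If $t_j\to\infty$ and $d(\vp^{a_j}_{t_j})\leq\delta$, then a subsequence of $\vp^{a_j}_{t_j}$ converges smoothly to $\vp_*$ modulo $G$.} Indeed, after applying elements of $G$, the flows $\vp^{a_j}_{t_j+t}$, $|t|<1$, subconverge smoothly by Lemma \ref{lem:2.2}. The entropy is constant along the limit, so the limit is a soliton. It lies in $G\vp_*$ by (i).

By (ii), there is $t_*$ such that $d(\vp^a_t)\neq\delta$ for all $a$ and all $t\geq t_*$. Since $d(\vp^0_t)=0$ and $d(\vp^a_t)$ is continuous in $a$, we get $d(\vp^1_t)<\delta$ for $t\geq t_*$. Now (ii) applies to every sequence of times tending to infinity, which proves the convergence. If $\vp_0$ is a soliton, then (i) shows that $\vp_0\in G\vp_*$.
\end{proof}

\begin{remark}
\label{rem:4.1}
Let $\T$ be as in Lemma \ref{lem:4.2}~(2). The $\T$-invariant part of ${\rm Re}\,{\mathfrak h}$ is the tangent space of $\T_\C\vp_*$. So the same proofs apply to $\T$-invariant metrics, with $\T_\C$ in place of $G$. In particular, every $\T$-invariant soliton belongs to $\T_\C\vp_*$.
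\end{remark}

%=========Section 5===================================================
\section{Solitons and stability}
\label{sect:5}
Fix a maximal compact torus $\T\subset G$. All such tori are conjugate, so the choice does not matter. Let $\cH^\T$ be the space of invariant metrics. For $\vp\in\cH^\T$, consider the function
\[
{\mathfrak t}\ni\eta\longmapsto\int e^{-\theta_\eta}\mu+\int\theta_\eta\beta=\int\big(e^{-\theta_\eta}+e^{-u}\theta_\eta\big)\mu .
\]
It is strictly convex and proper. It does not depend on $\vp$, by the Duistermaat-Heckman theorem and because $\cL(\gamma^*\vp)-\cL(\vp)$ depends only on the determinant of $\gamma$ on $E$. Let $\xi$ be its minimum point and put $\nu=e^{-\theta_\xi}\mu$. Then
\begin{equation}
\int\theta_\eta(\beta-\nu)=0\qquad\text{for all }\eta\in{\mathfrak t}. \label{eq:5.1}
\end{equation}
The constants are among the $\theta_\eta$, so $\nu$ is a probability measure. It is comparable to $\mu$, uniformly in $\vp$. If $u=\theta_\eta$ for some $\eta\in{\mathfrak t}$, then $\eta$ is a critical point of the above function, so $\eta=\xi$ and $\beta=\nu$.

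We recall four known facts.
\begin{enumerate}[(a)]
\item If $\Phi_s$ is a $\T$-invariant geodesic with velocity $U$, then $\exp(-s\sqrt{-1}\eta)^*\Phi_s$ is a geodesic with velocity $U-\theta_\eta$.
\item There is a functional $I_\xi$ on $\cH^\T$ with $\delta I_\xi=\int\delta\vp\,\nu$. It extends continuously to uniform limits. Along an invariant geodesic from $\psi$ it is affine, with slope $\int U\nu_\psi$ (\cite{BW14}, \cite{HL23}).
\item The length $\int\!\int|\dot\vp|\mu\,dt$ defines a $G$-invariant distance $d_1$. Along a geodesic, $d_1(\psi,\Phi_s)=s\int|U|\mu_\psi$. Moreover $d_1(\psi,\vp)$ is comparable to $\int|\vp-\psi|(\mu_\vp+\mu_\psi)$ \cite{Dar15}.
\item A normal semiample test configuration $\cT$ and $\psi\in\cH$ determine a geodesic ray $\Phi$ from $\psi$, of class $C^{1,1}_{\rm loc}$, with $|\Phi_s-\psi|\leq Cs$. It extends to a locally bounded metric on $\cT$, and it dominates every subgeodesic ray from $\psi$ which is at most $\Phi+O(1)$ (\cite{PS07}, \cite{BBJ21}, \cite{CTW18}). The distribution of its velocity $U$ under $\mu_\psi$ is the Duistermaat-Heckman measure of $\cT$ \cite{His16}.
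\end{enumerate}
Suppose that $\cT$ is $\T$-equivariant and $\psi\in\cH^\T$. Applying (d) to the twists of $\cT$, we see that the joint distribution of $U$ and the $\theta_\eta$ is the Duistermaat-Heckman measure of the $\T_\C\times\C^*$-action on the central fiber.

For a subgeodesic ray with $|\Phi_s-\psi|\leq Cs$, put
\[
\ell(\Phi)=\lim_{s\to\infty}\frac{\cL(\Phi_s)}{s},\qquad
F^\lambda(\Phi)=\Big\{\sigma\in E\;\Big|\;\int_0^\infty e^{\lambda s}h_{\Phi_s}(\sigma)\,ds<\infty\Big\}.
\]

\begin{lemma}[cf. \cite{DX22}]
\label{lem:5.1}
$\ell(\Phi)$ is the mean of the $N$ jumping numbers of the filtration $F^\lambda(\Phi)$.
\end{lemma}
\begin{proof}
Write $h_s=h_{\Phi_s}$. For $R>0$, choose an $h_0$-orthonormal basis in which $h_R={\rm diag}(e^{-\lambda_iR})$. Then $|\lambda_i|\leq C$. Theorem \ref{the:2.1}, applied to the dual basis, and the Cauchy-Schwarz inequality give
\[
h_s\geq N^{-1}{\rm diag}(e^{-\lambda_is})\qquad(0\leq s\leq R).
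\]
Let $R\to\infty$ along a sequence for which the bases and the $\lambda_i$ converge. The inequality then holds for all $s$, and $\sum\lambda_i=N\ell(\Phi)$. So the determinants of the two sides agree up to a factor $e^{o(s)}$. This forces $h_s\leq e^{o(s)}{\rm diag}(e^{-\lambda_is})$. Hence the $\lambda_i$ are the jumping numbers.
\end{proof}

The ray of a test configuration has the form $\Phi=\psi+c\log|{\mathfrak a}|^2+rs+O(1)$, where ${\mathfrak a}$ is an ideal on $M\times\C$ and $c,r$ are rational. Then $\sigma\in F^\lambda(\Phi)$ means that $|\sigma|^2|{\mathfrak a}|^{-2c}|\zeta|^{-2(\lambda-r+1)}$ is locally integrable, which is a multiplier ideal condition. Thus the following numbers are algebraic invariants of $\cT$, independent of $\psi$.

\begin{definition}
\label{def:5.1}
For a test configuration $\cT$ with ray $\Phi$ and velocity $U$, put
\[
{\bf H}(\cT)=-\ell(\Phi)-\log\int e^{-U}\mu_\psi .
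\]
If $\cT$ is $\T$-equivariant and $\psi\in\cH^\T$, put
\[
{\bf D}(\cT)=\ell(\Phi)-\int U\nu_\psi,\qquad
\|\cT\|=\|U\|_\T:=\min_{\eta\in{\mathfrak t}}\int|U-\theta_\eta|\mu_\psi .
\]
We call $(M,L)$ \textbf{uniformly stable} if there is $\delta>0$ such that ${\bf D}(\cT)\geq\delta\|\cT\|$ for all $\T$-equivariant $\cT$.
\end{definition}

For $L=-K_M$, the invariant ${\bf D}$ is the modified Ding invariant of \cite{BW14} and \cite{HL23}. The next lemma adapts the approximation by multiplier ideals of Berman-Boucksom-Jonsson \cite{BBJ21}.

\begin{lemma}
\label{lem:5.2}
Let $\Phi^j_s$, $0\leq s\leq R_j$, be geodesics from $\psi$ with velocities $U_j$. Assume that $R_j\to\infty$, $|\Phi^j_s-\psi|\leq Cs$ and
\[
\limsup_{j\to\infty}\frac{\cL(\Phi^j_{R_j})-\cL(\psi)}{R_j}\leq b .
\]
After passing to a subsequence in $j$, there is a sequence of test configurations whose rays $\Psi^k$ from $\psi$ and velocities $V_k$ satisfy
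\[
V_k\geq\limsup_{j\to\infty}U_j\quad\text{on }M,\qquad \lim_{k\to\infty}\ell(\Psi^k)\leq b .
\]
If the $\Phi^j$ are $\T$-invariant, the test configurations are $\T$-equivariant.
\end{lemma}
\begin{proof}
Subtracting an integer multiple of $s$, we may assume $\psi-Cs\leq\Phi^j_s\leq\psi$. A subsequence converges in $L^1_{\rm loc}$ and almost everywhere to a subgeodesic ray $\Phi$ with the same bounds. By convexity in $s$ and Hartogs' lemma,
\[
\Phi_s\geq\limsup_j\Phi^j_s\geq\psi+s\limsup_jU_j .
\]
By the convexity of $\cL$ and dominated convergence, $\ell(\Phi)\leq b$.

The psh metric $\Phi$ extends across $\zeta=0$. Its multiplier ideals ${\mathfrak a}_k={\mathcal J}(k\Phi)$ are $\C^*$-invariant and trivial outside $\zeta=0$. They are $\T$-invariant if $\Phi$ is. There is $k_0$ such that $(k+k_0)L\otimes{\mathfrak a}_k$ is globally generated for all $k$ \cite[Section 5]{BBJ21}. So the normalized blow-up of ${\mathfrak a}_k$ is a test configuration, with ray
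\[
\Psi^k=\psi+\frac{1}{k+k_0}\log|{\mathfrak a}_k|^2+O(1).
\]
The Ohsawa-Takegoshi theorem gives $\Phi\leq\Psi^k+O(1)$, so $\Phi\leq\Psi^k$ by (d). This proves the inequality for $V_k$.

Let $k$ run over the powers of $2$. By subadditivity ${\mathfrak a}_{2k}\subset{\mathfrak a}_k^2$, so the spaces $F^\lambda(\Psi^k)$ decrease with $k$. They contain $F^\lambda(\Phi)$. Since $E$ is finite dimensional, Lemma \ref{lem:5.1} will give $\ell(\Psi^k)\to\ell(\Phi)$ once we show that
\[
\bigcap_kF^\lambda(\Psi^k)\subset F^{\lambda-\varepsilon}(\Phi)\qquad\text{for all }\varepsilon>0 .
\]
Let $\sigma$ lie in the intersection, and put $W_k=\{\Psi^k>\Phi+\varepsilon s,\ s\geq1\}$. Outside $W_k$, the measure $e^{(\lambda-\varepsilon)s}|\sigma|^2e^{-\Phi}ds$ has finite mass because $\sigma\in F^\lambda(\Psi^k)$. On $W_k$ we have
\[
\log|{\mathfrak a}_k|^2-k(\Phi-\psi)\geq(k\varepsilon-k_0C)s-O(1).
\]
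So the definition of ${\mathfrak a}_k$ gives $\int_{W_k}e^{(k\varepsilon-k_0C-1)s}\mu_\psi\,ds<\infty$. Our measure is at most a constant times $e^{(\lambda+C)s}\mu_\psi\,ds$. Hence it has finite mass on $W_k$ too, if $k$ is large.
\end{proof}

\begin{theorem}
\label{the:5.1}
Along every solution of \eqref{eq:2.1},
\[
\lim_{t\to\infty}H(\vp_t)=\inf_{\cH}H=\sup_{\cT}{\bf H}(\cT).
\]
\end{theorem}
\begin{proof}
The first equality is Lemma \ref{lem:4.1}. For the ray of $\cT$ from any $\psi$, convexity gives $\int U\beta_\psi\leq\ell(\Phi)$. So $H(\psi)\geq{\bf H}(\cT)$ by \eqref{eq:4.2}.

Conversely, let $\Phi^j$ be the geodesic from $\psi=\vp_0$ to $\vp_j$ with $R_j=j$. Since $u$ is uniformly bounded, $|\Phi^j_s-\psi|\leq Cs$. By \eqref{eq:2.6}, Lemma \ref{lem:5.2} applies with $b=-\inf H$. By \eqref{eq:4.1}, $\int e^{-U_j}\mu_\psi\leq1$, so Fatou's lemma gives $\int e^{-V_k}\mu_\psi\leq1$. Hence the resulting test configurations satisfy $\liminf_k{\bf H}(\cT_k)\geq\inf H$.
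\end{proof}

We turn to the existence of solitons. The functional $D=\cL-I_\xi$ is convex along invariant geodesics, and it is $\T_\C$-invariant by \eqref{eq:5.1}. For a solution $\vp_t\in\cH^\T$, the path $\tilde\vp_t=\exp(-t\sqrt{-1}\xi)^*\vp_t$ has time derivative $u-\theta_\xi=\log(\nu/\beta)$. Therefore
\begin{equation}
\frac{d}{dt}D(\vp_t)=\frac{d}{dt}D(\tilde\vp_t)=-e(t),\qquad e(t):=\Ent(\beta|\nu)+\Ent(\nu|\beta)\geq0, \label{eq:5.2}
\end{equation}
where $\Ent$ denotes relative entropy. By Pinsker's inequality, the $d_1$-speed of $\tilde\vp_t$ is at most
\begin{equation}
C\int|\log(\nu/\beta)|\nu\leq C\Big(\Ent(\nu|\beta)+\int|\beta-\nu|\Big)\leq C\big(e+\sqrt{2e}\big). \label{eq:5.3}
\end{equation}
Next fix $\psi\in\cH$, and let $\vp=\gamma^*\vp_t$ with $\gamma\in G$ and $t\geq t_0$. Apply Lemma \ref{lem:3.5} to the $\omega_\vp$-psh function $\psi-\vp$, and Green's formula for $\omega_\psi$ to $\vp-\psi$. By (c) we obtain
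\begin{equation}
\sup|\vp-\psi|\leq C(\psi,H_0)\big(d_1(\psi,\vp)+1\big). \label{eq:5.4}
\end{equation}

\begin{theorem}
\label{the:5.2}
The class $2\pi c_1(L)$ contains a soliton if and only if $(M,L)$ is uniformly stable.
\end{theorem}
\begin{proof}
Assume uniform stability, and run the flow from $\psi\in\cH^\T$. For each integer $j$, choose $\gamma_j\in\T_\C$ minimizing $R_j=d_1(\psi,\gamma_j^*\vp_j)$. The minimum exists by (a) and (c). If $R_j$ has a bounded subsequence, then \eqref{eq:5.4}, Theorem \ref{the:3.1} and Lemma \ref{lem:2.2} give a smooth limit of the flows $\gamma_j^*\vp_{j+t}$. Its entropy is constant, so it is a soliton.

Suppose instead that $R_j\to\infty$. Let $\Phi^j_s$, $0\leq s\leq R_j$, be the geodesic from $\psi$ to $\gamma_j^*\vp_j$. Then $\|U_j\|_\T=1$ by minimality, and $|\Phi^j_s-\psi|\leq Cs$ by \eqref{eq:5.4}. We may assume that $\int U_j\nu_\psi$ converges to a number $b$. Since $D(\gamma_j^*\vp_j)\leq D(\psi)$, fact (b) shows that Lemma \ref{lem:5.2} applies with this $b$.

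For fixed $k$, the functions $(U_j-V_k)_+$ are bounded and tend to $0$ pointwise. Hence
\[
\varepsilon_k:=\int V_k\nu_\psi-b=\lim_{j\to\infty}\int|V_k-U_j|\nu_\psi\geq0 .
\]
Stability gives $\delta\|V_k\|_\T+\varepsilon_k\leq\ell(\Psi^k)-b$. So both $\|V_k\|_\T$ and $\varepsilon_k$ tend to $0$. But the triangle inequality gives $1\leq\|V_k\|_\T+C\varepsilon_k$, a contradiction.

Conversely, let $\vp_*$ be a soliton. By Lemma \ref{lem:4.2}, we may assume that $\vp_*\in\cH^\T$ and that $\beta=\nu$ at $\vp_*$. By convexity, $\vp_*$ minimizes $D$, and ${\bf D}(\cT)\geq0$ for every equivariant $\cT$. We use the flow to regularize almost minimizers, in the spirit of \cite{PSSW08}.

If uniform stability fails, there are $\cT_j$ with $\|\cT_j\|>0$ and ${\bf D}(\cT_j)/\|\cT_j\|\to0$. Take the point $s=1/\|\cT_j\|$ on the ray of $\cT_j$ from $\vp_*$. By (a) and (c), its distance from $\T_\C\vp_*$ is $1$. By convexity, the value of $D-D(\vp_*)$ there is at most ${\bf D}(\cT_j)/\|\cT_j\|$. Approximating these points uniformly, and applying elements of $\T_\C$, we get $\vp^j\in\cH^\T$ with
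\[
D(\vp^j)\to D(\vp_*),\qquad d_1(\vp^j,\T_\C\vp_*)\to1,\qquad d_1(\vp^j,\vp_*)\leq2 .
\]

Run the flow from $\vp^j$. By \eqref{eq:5.2}, $\int_0^\infty e_j(t)\,dt\to0$. Since $H\leq\Ent(\beta|\nu)+\sup|\theta_\xi|$ and $H$ decreases, $H(\vp^j_1)$ is bounded independently of $j$. So Theorem \ref{the:3.1} and \eqref{eq:5.4} hold with uniform constants for $t\geq t_2-1$, where $t_2$ is independent of $j$. By \eqref{eq:5.3}, $d_1(\vp^j,\tilde\vp^j_{t_2})\to0$. By \eqref{eq:5.4} and Lemma \ref{lem:2.2}, a subsequence of $\tilde\vp^j_{t_2}$ converges smoothly in $\cH^\T$. The limit minimizes $D$, so it satisfies $\beta=\nu$ and is a soliton. Its distance from $\T_\C\vp_*$ is $1$, which contradicts Remark \ref{rem:4.1}.
\end{proof}

%=========Section 6===================================================
\section{Solitons and extremal metrics}
\label{sect:6}
In this section $L$ is any ample line bundle, and we apply the theory to $kL$ for large $k$. We write $\Scal=\tr_\omega\Ric$. The expansion of the Bergman kernel of $K_M+kL$ \cite[Chapter 4]{MM07} gives
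\begin{equation}
2k\,u_{k\vp}\sim\Scal(\omega_\vp)-\overline{\Scal}+k^{-1}b_1(\vp)+k^{-2}b_2(\vp)+\cdots . \label{eq:6.1}
\end{equation}
It holds in every $C^l$-norm, uniformly on compact subsets of $\cH$, and the coefficients depend smoothly on $\vp$. So after rescaling, the formal limit of \eqref{eq:1.3} as $k\to\infty$ is the Calabi flow.

Below, all functions are real and $\T$-invariant. The exponent in a bound $O(k^C)$ depends only on $m$ and on the norms involved, while the implied constant may depend on other data.

\begin{lemma}
\label{lem:6.1}
Let $\psi_k\to\psi$ smoothly in $\cH^\T$, and let
\[
\cA_kf=-\Delta f+{\rm Re}\langle\partial u,\partial f\rangle-f+\cB f
\]
be the operator of the quadratic form $Q$ at the metric $k\psi_k$. Its kernel is $\{\theta_\eta\,|\,\eta\in{\mathfrak t}\}$. On the orthogonal complement in $L^2(\beta)$, its inverse has norm $O(k^C)$ from $C^{l,\alpha}$ to $C^{l+2,\alpha}$.
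\end{lemma}
\begin{proof}
The kernel is given by Lemma \ref{lem:2.1} and the maximality of $\T$. We have $N=O(k^m)$ and $\beta/\mu\to1$ smoothly, and sections of unit $L^2$-norm have $C^l$-norm $O(k^C)$. So $\cB:L^2\to C^l$ has norm $O(k^C)$. By elliptic estimates, it suffices to show that the first positive eigenvalue $\lambda$ satisfies $\lambda^{-1}=O(k^C)$.

We may assume $\lambda\leq1$. Then a normalized eigenfunction $f$ has $\|f\|_{C^3}=O(k^C)$. By \eqref{eq:2.4}, \eqref{eq:2.5} and the Cauchy-Schwarz inequality,
\[
\Big(\int|\bar\partial\nabla f|^2\beta\Big)^2\leq Q(f)\cdot\frac1N\sum_i\big\langle\Box'(\Box'+1)a_i,a_i\big\rangle\leq\lambda\cdot O(k^C).
\]
On invariant real functions, the kernel of $\bar\partial\nabla$ has dimension $\dim\T$ for every metric in $\cH^\T$. So the first positive eigenvalue of the form $\int|\bar\partial\nabla f|^2\mu$ for $\omega_{\psi_k}$ is bounded below. After scaling the metric by $k$, this gives $\int|\bar\partial\nabla f|^2\beta\geq ck^{-2}$, and the lemma follows.
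\end{proof}

\begin{theorem}
\label{the:6.1}
If $\omega_\psi\in2\pi c_1(L)$ is extremal, then for all large $k$ there are solitons $\omega_k\in2\pi c_1(kL)$ with $k^{-1}\omega_k\to\omega_\psi$ in $C^\infty$. The flow \eqref{eq:1.3} in $2\pi c_1(kL)$ converges to $\omega_k$ modulo automorphisms from every initial metric.
\end{theorem}
\begin{proof}
By \cite{Cal85}, we may assume that $\psi\in\cH^\T$ and $\Scal-\overline{\Scal}=\theta_{\eta_0}$ with $\eta_0\in{\mathfrak t}$. The linearization of $(\vp,\eta)\mapsto\Scal(\omega_\vp)-\overline{\Scal}-\theta_\eta(\vp)$ at $(\psi,\eta_0)$ is
\[
(f,\eta)\longmapsto-(\bar\partial\nabla)^*\bar\partial\nabla f-\theta_\eta(\psi),
\]
which is onto the invariant functions. So we can correct $(\psi,\eta_0)$ order by order in \eqref{eq:6.1}, as in Donaldson's construction of balanced metrics \cite{Don01}. For any fixed $r$, this gives $\psi_k=\psi+\sum_{i=1}^rk^{-i}f_i$ and bounded $\eta_k\in{\mathfrak t}$ with
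\[
u_{k\psi_k}-\theta_{\eta_k}(k\psi_k)=O(k^{-r})
\]
in every $C^l$-norm.

For $f\in C^{l+2,\alpha}$ orthogonal to $\ker\cA_k$ and $\eta\in{\mathfrak t}$, put
\[
{\mathcal F}_k(f,\eta)=u_{k\psi_k+f}-\theta_{\eta_k+\eta}(k\psi_k+f)\in C^{l,\alpha}.
\]
The variation of $\theta_\eta$ in the direction $f$ is ${\rm Re}\langle\partial\theta_\eta,\partial f\rangle$. So by \eqref{eq:2.3}, the derivative of ${\mathcal F}_k$ at $0$ differs from $(f,\eta)\mapsto-\cA_kf-\theta_\eta$ by an operator of norm $O(k^{C-r})$. For large $r$, Lemma \ref{lem:6.1} shows that this derivative has an inverse of norm $O(k^C)$. The bounds for sections used in that lemma also show that the second derivative of ${\mathcal F}_k$ is $O(k^C)$ on a ball of radius $k^{-C}$.

These exponents are independent of $r$, and ${\mathcal F}_k(0)=O(k^{-r})$. For large $r$, the contraction mapping theorem gives a zero of ${\mathcal F}_k$ of size $O(k^{C-r})$. It is smooth by elliptic regularity, and it is a soliton. This gives convergence in $C^l$ for any given $l$, and a diagonal choice gives convergence in $C^\infty$. The last assertion is Theorem \ref{the:4.1}.
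\end{proof}

\begin{example}
Let $M={\mathbb P}(E_0\oplus E_\infty)\to S$ be an admissible bundle over a local product of constant scalar curvature manifolds, as in \cite{Tak15}. An admissible class with sufficiently small admissible data $\{x_a\}$ contains an extremal metric \cite{ACGT08}. Suppose that such a class is proportional to $c_1(L)$. Then for all large $k$, the pair $(M,kL)$ is uniformly stable, and the adjoint K\"ahler-Ricci flow in $2\pi c_1(kL)$ converges smoothly to a soliton modulo automorphisms. The initial metric need not be admissible, or even $U(1)$-invariant.
\end{example}

%=========References===================================================
\end{document}
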